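\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}\newcommand{\C}{\mathbb C}
\newcommand{\al}{\alpha}\newcommand{\e}{\varepsilon}\newcommand{\pa}{\partial}
\newcommand{\La}{\Lambda}\newcommand{\Om}{\Omega}
\newcommand{\cH}{\mathcal H}\newcommand{\cA}{\mathcal A}\newcommand{\cI}{\mathcal I}
\newcommand{\dd}{\mathfrak d}\newcommand{\td}{\widetilde\delta}

\begin{document}

\title[Instability of the circular gSQG patch]{Nonlinear instability of the circular patch for the generalized SQG equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study patch solutions of the generalized surface quasi-geostrophic equation near the disk, for $\al\in(1,2)$. We prove that for a dense $G_\delta$ set of $\al$ the disk is Lyapunov unstable in all sufficiently high Sobolev spaces: given any bound, there are arbitrarily small analytic perturbations that do not stay below it.

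In this range the dispersion is superlinear and there are no nontrivial three-wave or four-wave resonances. The growth is produced by Arnold diffusion, in a system formed by three resonances of higher order.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The gSQG equations}
The generalized surface quasi-geostrophic (gSQG) equations are
\[
\pa_t\theta+u\cdot\nabla\theta=0,\qquad u=-\nabla^\perp(-\Delta)^{-1+\al/2}\theta,\qquad (x,t)\in\R^2\times\R_+ .
\]
They reduce to 2D Euler for $\al=0$ and to SQG for $\al=1$. Throughout this paper $\al\in(1,2)$. A patch is a solution $\theta=\mathbf 1_{D(t)}$. We write patches of area $\pi$ close to the unit disk as
\[
D(t)=\{\rho e^{ix}:\rho^2\le 1+2h(x,t)\},\qquad x\in\T=\R/2\pi\Z,\qquad \int_\T h\,dx=0 .
\]
After a normalization of time and orientation the boundary evolves by
\begin{equation}\label{eq}
\pa_th=\pa_x\nabla\mathcal E(h),\qquad \mathcal E(h):=\frac1{4\pi}\int_{D}\int_D\frac{dz\,dz'}{|z-z'|^\al},
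\end{equation}
where the gradient is taken in $L^2(dx/2\pi)$; see \cite[Proposition 2.1]{HHM} and \cite{BCGS}. The disk $h=0$ is an elliptic equilibrium of this quasilinear Hamiltonian equation.

\subsubsection{Local regularity and singularities}
Local existence of regular patches is due to Rodrigo \cite{Ro}, Gancedo \cite{Ga}, Chae--Constantin--C\'ordoba--Gancedo--Wu \cite{CCCGW} and Gancedo--Patel \cite{GP}. Singularities have been constructed for small $\al$ next to a wall \cite{KRYZ} and for touching patches \cite{JZ}, and for unbounded self-similar fronts when $\al>7/4$ \cite{GSP}. These solutions are far from equilibrium in strong norms.

\subsubsection{Global solutions and stability}
C\'ordoba--G\'omez-Serrano--Ionescu \cite{CGI} proved that the half-plane patch is globally stable under small localized perturbations when $\al\in(1,2)$. See \cite{HSZ,AA} for other values of $\al$. The mechanism is dispersive decay. They singled out the disk as a natural bounded counterpart, and left that case open.

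Near the disk there is no decay, and the results available for $\al\in(1,2)$ all point towards stability. There are rotating solutions \cite{CCG}. G\'omez-Serrano--Ionescu--Park \cite{GIP} constructed large families of linearly stable quasiperiodic solutions. Berti--Cuccagna--Gancedo--Scrobogna \cite{BCGS} showed that all perturbations of size $\e$ in $H^s$ keep this size for a time $\e^{-2}$. See \cite{HHM,MMS} for $\al<1$. These results do not decide whether small perturbations stay small for all time.

\subsubsection{Growth of Sobolev norms}
The corresponding question for Hamiltonian PDE was raised by Bourgain \cite{Bo}. Arbitrarily large growth from small data was obtained for the cubic Schr\"odinger equation on $\T^2$ in \cite{CKSTT,GK}, through four-wave resonances. On the circle, growth is known for the Szeg\H o equation \cite{GG} and for equations with specially chosen potentials and nonlinearities \cite{Gi}. It is also known for quasilinear equations with \emph{sublinear} dispersion, by the work of Maspero--Murgante \cite{MM} and Langella--Maspero--Murgante--Terracina \cite{LMMT}. There, high frequencies travel slowly and can be trapped by a transport term. None of these mechanisms is available for \eqref{eq} when $\al>1$.

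Arnold diffusion \cite{Ar} has been used to move energy in infinite lattices \cite{GiGu}, and to destabilize elliptic equilibria in finite dimensions after perturbing the Hamiltonian \cite{FPSS}. Chaotic exchanges among finitely many modes of a PDE were constructed in \cite{GGMP}.

\subsection{The main theorem}
We show that for generic $\al\in(1,2)$ the disk is not stable.

\begin{theorem}\label{main}
There are a number $s_0$ and a dense $G_\delta$ set $\mathcal G\subset(1,2)$ with the following property. Let $\al\in\mathcal G$, $s\ge s_0$ and $M\ge1$. Then there is a real trigonometric polynomial $h_0$ with mean zero and
\[
\|h_0\|_{H^s}\le 1/M
\]
such that \eqref{eq} has no solution $h\in C([0,\infty):H^s(\T))$ with $h(0)=h_0$ and $\sup_{t\ge0}\|h(t)\|_{H^s}\le M$.
\end{theorem}

The instability is not a failure of local existence. By \cite[Theorem 1.1]{BCGS}, for $s$ large there is $\e_*=\e_*(\al,s)>0$ such that all data of $H^s$ norm at most $\e_*$ have a unique solution on a common time interval. Hence, for $\al\in\mathcal G$ and $s$ large, there are solutions $h\in C([0,T]:H^s)$ with $\|h(0)\|_{H^s}$ arbitrarily small and $\|h(T)\|_{H^s}>\e_*$. In particular there is no interval of exponents in $(1,2)$ on which the disk is Lyapunov stable in high Sobolev spaces. The only parameter we vary is $\al$; the equation is not otherwise modified.

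The theorem has limits. The set $\mathcal G$ is generic in the sense of Baire, and we do not claim that it has positive measure. The absolute constant $s_0$ is large. The data are small in the same space in which the growth is measured. We do not decide whether small solutions can blow up.

\subsection{Main ideas of the proof}
The linear frequencies $\Om(k)\approx\gamma k^\al$ are convex, so the quartic normal form depends only on the actions. Resonances of higher order exist, but the quartic term detunes each of them long before it has moved a noticeable amount of action. To overcome this we excite three disjoint groups of modes, each of which forms a resonance.

\subsubsection{The three resonances}
Group $0$ consists of six modes of bounded frequency, tuned by the choice of $\al$. It behaves like a pendulum. Groups $1$ and $2$ consist of many modes of frequency about $K\gg1$, tuned by a local limit theorem proved in the manner of Davenport--Heilbronn \cite{DH}. Group $1$ is a clock, which makes the separatrix of the pendulum chaotic. Group $2$ contains one mode whose frequency is much larger than those of the modes that feed it.

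We need the coupling constants of these resonances to be nonzero. They are Birkhoff coefficients of arbitrarily high order, of the kind considered by Zakharov--Schulman \cite{ZS}. We avoid computing them by using the functional Schanuel theorem of Ax \cite{Ax}.

\subsubsection{The normal form}
We must follow the solution for a time that is a large power of $K$, without losing derivatives. We control the unexcited modes only through their total action. This quantity is conserved by the quadratic interactions that are responsible for the loss of derivatives. So a finite-dimensional normal form suffices, a variant of the weak normal form of Baldi--Berti--Montalto \cite{BBM}. Higher norms are supplied by the assumption that the solution stays bounded.

\subsubsection{Diffusion}
Each turn of the pendulum gives a small kick to the action of group $2$. The clock lets us choose the waiting times between turns, and we choose them so that all kicks have the same sign. This is Arnold's mechanism, in the form of a separatrix map as in Treschev \cite{Tr}. The shadowing is done by a degree argument in the style of \cite{ZG}, which tolerates the errors coming from the PDE.

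\subsection{Organization}
Section \ref{prelim} expands the Hamiltonian, proves the nondegeneracy lemmas and states the main proposition. We choose the modes in section \ref{modes}, reduce to a finite-dimensional system in section \ref{nf}, and construct the diffusing solution in section \ref{diff}.

\section{Preliminaries and the main proposition}\label{prelim}

\subsection{Notation}
We write $h=\sum_{k\ne0}h_ke^{ikx}$, $h_k=|k|^{1/2}u_k$, and
\[
\|h\|_{H^s}^2=\sum|k|^{2s}|h_k|^2,\qquad \|u\|:=\sum|k|^{3/2}|u_k|,\qquad \La(\xi):=\xi|\xi|^{\al-1}.
\]
For integer vectors $|n|$ is the $\ell^1$ norm, and $\La$ and $\Om$ act on vectors entrywise. We write $\sigma_i$ for the sign of the $i$th entry of a tuple of frequencies.

The large parameter is $K$. In powers $K^C$, the letter $C$ is an absolute constant. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on all parameters fixed before $K$, and are locally uniform in $\al$. The exception is $O(\e)$, where the constant is absolute.

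\subsection{Expansion of the Hamiltonian}
In the coordinates $x$ and $y=(\rho^2-1)/2$ the area element is $dx\,dy$, and
\[
|z-z'|^2=(\rho-\rho')^2+\rho\rho'\dd^2,\qquad \dd:=2|\sin((x-x')/2)| .
\]
Put $h=h(x)$, $h'=h(x')$. For the symmetric kernel $|z-z'|^{-\al}$ we use the identity $2\int^h\!\!\int^{h'}=\int^h\!\!\int^h+\int^{h'}\!\!\int^{h'}-\int_{h'}^h\!\int_{h'}^h$ in the variables $y,y'$. In a rotating frame, \eqref{eq} becomes $\pa_th=-\pa_x\nabla\cH(h)$ with
\begin{equation}\label{H}
\cH(h)=\frac1{8\pi}\iint_{\T^2}\frac{(h-h')^2}{\dd^{\al}}\Psi\Big(h,h',\frac{h-h'}{\dd}\Big)dx\,dx'+\int_\T V(h)\,dx,
\end{equation}
\[
\Psi(h,h',p)=\int_0^1\!\!\int_0^1\Big(\rho\rho'+\frac{4(t-t')^2p^2}{(\rho+\rho')^2}\Big)^{-\al/2}dt\,dt' .
\]
Here $\rho^2=1+2h'+2t(h-h')$, and similarly for $\rho'$. The function $V$ is analytic and vanishes to second order at $0$. The value $V''(0)$ is determined by the frame, which does not affect Sobolev norms.

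We recall the classical formula
\begin{gather*}
\int_\T\frac{1-\cos kx}{|2\sin(x/2)|^\al}\,dx=W(k)-W(0),\\
W(k):=\gamma\frac{\Gamma(|k|+\al/2)}{\Gamma(|k|+1-\al/2)},\qquad\gamma:=\frac{2\Gamma(2-\al)\sin(\pi\al/2)}{\al-1}.
\end{gather*}
The function $W$ is positive and increasing on $\mathbb N$. Also $W(k)=\gamma|k|^{\al-1}(1+O(k^{-2}))$, and this expansion can be differentiated in $k$ and $\al$. We set $\Om(k):=kW(k)$ and choose the frame so that
\[
\cH=\sum_{k>0}\Om(k)|u_k|^2+\sum_{p\ge3}\ \sum_{k_1+\dots+k_p=0}c_p(k_1,\dots,k_p)\,h_{k_1}\cdots h_{k_p},
\]
with $c_p$ real, even and symmetric. The equation is $i\pa_tu_k=\pa\cH/\pa\overline{u_k}$ for $k>0$, and it conserves $\|h\|_{L^2}$. Since $W$ is increasing,
\begin{equation}\label{super}
\Om(j+j')-\Om(j)-\Om(j')\gtrsim j'j^{\al-1}\qquad(1\le j'\le j).
\end{equation}

\begin{lemma}\label{coef}
(i) $\cH$ is analytic near $0$ in the norm $\|u\|$, and $|c_p(k)|\lesssim\max|k_i|^{\al+p-3}$.

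(ii) If $k/K\to\xi$ then $K^{3-\al-p}c_p(k)\to c_p^\flat(\xi)$. Here $c_p^\flat=0$ for odd $p$, and for even $p$
\begin{equation}\label{flat}
c_p^\flat(\xi)=C_{p,\al}\sum_{J\subset\{1,\dots,p\}}(-1)^{|J|}\xi_J^{p-3}\La(\xi_J),\qquad \xi_J:=\sum_{i\in J}\xi_i,\quad C_{4,\al}\ne0 .
\end{equation}

(iii) $6c_3(k_1,k_2,k_3)=-\frac\al2\big(W(k_1)+W(k_2)+W(k_3)+v\big)$ for a constant $v=v(\al)$.

(iv) Solutions that are bounded in $H^5$ and small in $H^2$ are determined by their data, and depend continuously on them in $H^{(\al-1)/2}$.
\end{lemma}

\begin{proof}
The Taylor terms of the first integrand in \eqref{H} are $h^ah'^b(h-h')^{2+2m}\dd^{-\al-2m}$. Each difference quotient costs at most one factor $|k_i|$, which gives analyticity. The symbol of such a term is $O(\max|k_i|^{\al+2m-1})$, and this proves (i).

Only the term with $a=b=0$ contributes to the limit in (ii). By dominated convergence the limit is a multiple of $\int_\R\prod_i(1-e^{-i\xi_ix})|x|^{2-\al-p}dx$, which is \eqref{flat}. Part (iii) follows from $\Psi=1-\frac\al2(h+h')+\cdots$.

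For (iv), the difference $f$ of two solutions satisfies $\pa_tf=-\pa_x\mathcal Lf$, where $\mathcal L(t)$ is an average of $\nabla^2\cH$. Thus $\frac d{dt}\langle\mathcal Lf,f\rangle=\langle(\pa_t\mathcal L)f,f\rangle$. By \eqref{H}, the right-hand side is $O(\|f\|_{H^{(\al-1)/2}}^2)$ and $\langle\mathcal Lf,f\rangle\asymp\|f\|_{H^{(\al-1)/2}}^2$.
\end{proof}

\subsection{Two normal form coefficients}
Eliminating the cubic terms of $\cH$ produces the quartic term $\frac12\sum T(k,j)|u_k|^2|u_j|^2$. For distinct $k,j>0$,
\[
\frac{T(k,j)}{kj}=24c_4(k,-k,j,-j)+\frac{36(k+j)c_3(k,j,-k-j)^2}{\Om(k)+\Om(j)-\Om(k+j)}+\frac{36(k-j)c_3(k,-j,j-k)^2}{\Om(k)-\Om(j)-\Om(k-j)} .
\]
For $j=k$ one omits the last term and divides by $2$. When $k$, $j$ and $|k-j|$ are comparable to $K$, or $k=j\asymp K$, the terms with $c_3$ contribute only $O(K^{\al+1})$ to $T$. So if $k/K$ tends to a tuple $\xi$ with distinct nonzero moduli, then
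\[
K^{-\al-3}\sum_{i,l}\sigma_i\sigma_lT(|k_i|,|k_l|)\to\mathcal Q^\flat(\xi):=12\sum_{i,l}(2-\delta_{il})\xi_i\xi_l\,c_4^\flat(\xi_i,-\xi_i,\xi_l,-\xi_l).
\]

\begin{lemma}\label{twist}
For fixed $j$, the function $T(k,j)$ extends smoothly to real $k\ge2j$, and
\[
T(k,j)=A_j\Om(k)+B_jk+C_jk^{2-\al}+O(k^{3-2\al}+k^{\al-2}),
\]
with the corresponding bounds on all derivatives. Moreover $j^{1-2\al}C_j$ has a nonzero limit as $j\to\infty$.
\end{lemma}

\begin{proof}
The quartic terms of \eqref{H} with $m=0$ contribute to $c_4(k,-k,j,-j)$ a combination of $W(k)$, $W(k+j)+W(k-j)$ and a constant. The term with $m=1$ contributes a multiple of $\int(1-\cos kx)(1-\cos jx)|2\sin(x/2)|^{-\al-2}dx$. Since $(1-\cos jx)/\sin^2(x/2)$ is an even trigonometric polynomial, this is a combination of a constant and finitely many $W(k+l)+W(k-l)$. Hence $kc_4=A\Om(k)+Bk+O(k^{\al-2})$.

By Lemma \ref{coef} (iii), the rest of $T$ equals $-\frac{\al^2}4[G(k+\frac j2)-G(k-\frac j2)]$, where
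\[
G(t):=\frac{(t^2-j^2/4)\big[W(t+\frac j2)+W(t-\frac j2)+W(j)+v\big]^2}{j^{-1}\big[\Om(t+\frac j2)-\Om(t-\frac j2)\big]-W(j)} .
\]
With $Y=\gamma t^{\al-1}$ and $R_j=((1+2/\al)W(j)+v)^2$, we have
\[
G(t)=t^2\frac{(2Y+W(j)+v)^2}{\al Y-W(j)}+O(t^{\al-1})=t^2\Big(\frac{4Y}\al+\mathrm{const}+\frac{R_j}{\al Y}\Big)+O(t^{4-2\al}+t^{\al-1}).
\]
Taking the centered difference proves the expansion, with $C_j=-\al(3-\al)jR_j/(4\gamma)$.
\end{proof}

Next let $k_1+\dots+k_r=0$. For $I\subset\{1,\dots,r-1\}$ define $U_I=1$ if $|I|=1$, and recursively
\begin{equation}\label{rec}
\begin{gathered}
N_I=\sum_{p\ge3}p!\sum_{\{I_1,\dots,I_{p-1}\}}c_p(k_{I_1},\dots,k_{I_{p-1}},-k_I)\,U_{I_1}\cdots U_{I_{p-1}},\\
U_I=\frac{k_IN_I}{\sum_{i\in I}\Om(k_i)-\Om(k_I)}\qquad(2\le|I|\le r-2).
\end{gathered}
\end{equation}
The inner sum runs over the partitions of $I$. We set $\cA(k):=N_{\{1,\dots,r-1\}}$. We define $\cA^\flat(\xi)$ in the same way, with $c_p^\flat$ and $\gamma\La$ in place of $c_p$ and $\Om$. If $k/K\to\xi$ and the denominators do not vanish at $\xi$, then $K^{3-\al-r}\cA(k)\to\cA^\flat(\xi)$.

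\subsection{Generic resonances}
Let $r\ge6$ be even and $V_r:=\{\xi\in\R^r:\sum\xi_i=0\}$. Let $\mathcal M_r$ be the set of $\xi\in V_r$ with $\sum\La(\xi_i)=0$ whose moduli $|\xi_i|$ are nonzero and not all equal. It is an analytic manifold of dimension $r-2$. It is nonempty, since it contains points of the form $(\eta,-\eta)$.

\begin{lemma}\label{indep}
Let $\al$ be irrational. Let $\ell_1,\dots,\ell_m$ be pairwise nonproportional nonzero real linear forms on $V_r$, with $\ell_i=\xi_i$ for $i\le r$. Suppose that a polynomial $P(\xi,Y)$ vanishes at $Y_\nu=\La(\ell_\nu(\xi))$ for all $\xi$ in a nonempty open set $\mathcal U\subset\mathcal M_r$. Then $P$ vanishes on the linear space $\{\xi\in V_r,\ Y_1+\dots+Y_r=0\}$.
\end{lemma}

\begin{proof}
Ax's theorem \cite[Theorem 3]{Ax} states that if holomorphic germs $y_1,\dots,y_n$ are linearly independent over $\mathbb Q$ modulo constants, then $\operatorname{trdeg}_\C\C(y,e^y)\ge n+\operatorname{rank}(dy)$. We shrink $\mathcal U$ whenever needed.

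Suppose that $t$ of the functions $\log|\ell_\nu|$ are linearly independent over $\R$ modulo constants on $\mathcal U$, and that their differentials have rank $r-2$. Since $\al$ is irrational, the theorem applies to them together with their multiples by $\al$. Discarding the $t$ logarithms, we obtain for these $\nu$
\begin{equation}\label{ax}
\operatorname{trdeg}_\C\C\big(\ell_\nu,\La(\ell_\nu)\big)\ge t+r-2 .
\end{equation}
Some $r-2$ of the $\xi_i$ are local coordinates on $\mathcal U$, so $\operatorname{trdeg}\C(\xi,\La(\xi))\ge2r-4$.

We claim that a rational $1$-form $\sum G_id\xi_i$ on $V_r$ whose pullback to $\mathcal U$ is zero must itself vanish at the points of $\mathcal U$. Indeed, $G_i=A+B\La'(\xi_i)$ on $\mathcal U$ for analytic functions $A,B$. If $B\not\equiv0$, then every $\La(\xi_i)$ lies in $\C(\xi,A,B)$. This field has transcendence degree at most $r+1<2r-4$, a contradiction.

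Apply the claim to the differential of a nonzero polynomial of least degree that vanishes on $\mathcal U$. We find that no such polynomial exists, so $\mathcal U$ is Zariski dense in $V_r$. Now apply it to $\sum a_\nu d\ell_\nu/\ell_\nu$, which is a nonzero rational form if $a\ne0$. It follows that all $m$ logarithms are independent modulo constants. So \eqref{ax} holds with $t=m$, and $m+r-2$ is the dimension of the linear space in the statement.
\end{proof}

For $n,n'\in\Z^r$ we write $n\equiv n'$ if $n-n'$ is a multiple of $(1,\dots,1)$. When several groups are present, this is understood in each group separately.

\begin{lemma}\label{generic}
Let $\al$ be irrational and $N\ge r$. On a dense open subset of $\mathcal M_r$ the following hold for all $|n|\le2N$:
\begin{itemize}
\item[(G1)] $n\cdot\xi\ne0$ unless $n\equiv0$;
\item[(G2)] $n\cdot\La(\xi)\ne\La(n\cdot\xi)$ unless $n\equiv0,\pm e_i$, and $n\cdot\La(\xi)\ne2\La(n\cdot\xi/2)$ unless $n\equiv0,\pm2e_i$;
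\item[(G3)] $\cA^\flat(\xi)\ne0$ and $\mathcal Q^\flat(\xi)\ne0$;
\item[(G4)] $\sum\La(\xi_i)^2/\xi_i\ne0$ and $\sum\La(\xi_i)\log|\xi_i|\ne0$.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to show that none of these functions vanishes on an open set. Lemma \ref{indep} gives (G1) and the first part of (G4) directly. It gives (G2) when $n\cdot\xi$ is not proportional to a coordinate. Otherwise $n\equiv ce_i$, and (G2) reduces to $c\ne\La(c)$ or $c\ne2\La(c/2)$. It also gives $\mathcal Q^\flat\not\equiv0$, because $\mathcal Q^\flat$ contains a nonzero multiple of $\xi_1\xi_2(\xi_1-\xi_2)\La(\xi_1-\xi_2)$.

By \eqref{flat} and \eqref{rec}, $\cA^\flat$ is a sum over trees. It is a rational function of $\xi$ and of the quantities $Y_I=\La(\xi_I)$, $I\subset\{1,\dots,r-1\}$. By Lemma \ref{indep} we may treat the $Y_I$ with $2\le|I|\le r-2$ as independent variables. Take the iterated residue at $Y_I=\sum_{i\in I}Y_i$ for
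\[
I=\{1,2,3\},\ \{1,\dots,5\},\ \dots,\ \{1,\dots,r-3\}.
\]
There are no cubic vertices, so only one tree has all these poles, namely a chain of quartic vertices. The vertex that joins the leaves $2j$ and $2j+1$ depends nontrivially on the free variable $Y_{\{2j,2j+1\}}$. So the residue is not zero.

Finally, suppose that $\sum\La(\xi_i)\log|\xi_i|$ vanishes on an open set. By Lagrange's rule all the $|\xi_i|$ solve one equation $t^{\al-1}(\al\log t+B)=A$. This equation has at most two roots, which contradicts (G1).
\end{proof}

Call $n$ \emph{simple} if $n\equiv\sigma_ie_i$ or $n\equiv\sigma_ie_i+\sigma_le_l$, where $i=l$ is allowed. Suppose that $n\not\equiv0$ is not simple, that $n\cdot\xi>0$, and that (G2) holds. Then, near $\xi$, the equation
\begin{equation}\label{root}
\La(y)+\La(n\cdot\xi-y)=n\cdot\La(\xi),\qquad0\le y\le n\cdot\xi/2,
\end{equation}
has either no root or one nondegenerate interior root $y=f_n(\xi)$.

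\begin{lemma}\label{nonlinear}
The function $f_n$ is not linear on any open subset of the ambient Euclidean space. If $\al$ is irrational, it is not linear on any open subset of $\mathcal M_r$.
\end{lemma}

\begin{proof}
Otherwise $\La(\ell)+\La(\ell')=n\cdot\La(\xi)$, with linear forms $0<\ell<\ell'$ and $\ell+\ell'=n\cdot\xi$. On the ambient space the powers $\La$ of nonproportional forms are linearly independent, and on $\mathcal M_r$ we have Lemma \ref{indep}. So $\ell=c|\xi_i|$ and $\ell'=c'|\xi_l|$.

If $i\ne l$ then $c^\al=c$ and $c'^\al=c'$, so $n$ is simple. If $i=l$ then $c^\al+c'^\al=c+c'\in\mathbb N$ with $0<c<c'$. This is impossible by convexity.
\end{proof}

We combine this with the following form of Weyl's theorem. Let $f$ be analytic and not affine on a ball, and let $g$ be continuous. Then $Kf(k/K)+g(k/K)$ is asymptotically equidistributed modulo $1$ as $k$ runs over the integer points of the dilated ball. Indeed, $\nabla f$ has an irrational component almost everywhere, and one linearizes on boxes of large fixed size.

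\subsection{The main proposition}
We fix, in this order, a large absolute constant $\kappa$, the number $s_0:=100\kappa$, and a small absolute constant $\e>0$.

\begin{proposition}\label{mainprop}
Let $M\ge s_0$ and let $\al_1\in(1,2)$ be irrational. Every neighborhood of $\al_1$ contains an open interval of exponents $\al$ for which the conclusion of Theorem \ref{main} holds, with this $M$, for all $s\in[s_0,M]$.
\end{proposition}

For each integer $M\geq s_0$ the union of these intervals is open and dense. We take $\mathcal G$ to be the intersection of these unions, and Theorem \ref{main} follows. It remains to prove the proposition.

\section{The choice of the modes}\label{modes}

The three groups have $r_0=6$, $r_1=r-2$ and $r_2=r$ modes, and their index sets are $\cI_0,\cI_1,\cI_2$. We call group $0$ \emph{low} and the other two \emph{high}. Here $r\in4\mathbb N$ is large in terms of $\kappa,\e,M,\al_1$, and then $N$ is large in terms of $r$ and $M$. We set
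\[
\delta:=K^{-\kappa},\qquad a:=K^{-s-1/2},\qquad L:=\log K .
\]
The low modes will have amplitude $\delta$ and the high modes amplitude about $a$.

\subsection{The shape of the high groups}
In this subsection $\al=\al_1$. Write $r=4p$. Take $p$ entries equal to $-1$, one entry $X$, and $3p-1$ entries $y=(p-X)/(3p-1)$. The equation $X^\al+(3p-1)y^\al=p$ has a root $X\in(1/3,p)$, and this root satisfies $X^\al\ge(1-2^{1-\al})p$. Perturbing, we find $\xi^2\in\mathcal M_r$ that satisfies (G1)--(G3) and
\begin{equation}\label{ratio}
\min_i\xi_i^2>-2,\qquad \big(\max_i\xi^2_i/2\big)^{2s_0+1}>100M^4r .
\end{equation}
(Superscripts on $\xi$ and $k$ label the groups.)

Let $\xi^1=t\eta$, where $\eta\in\mathcal M_{r-2}$ satisfies (G1)--(G3) and $t>0$ is small. Then (G1) and (G2) hold for the combined vector $(\xi^1,\xi^2)$. To see this, write $n=(n^1,n^2)$. The only case that needs comment is $n^1\not\equiv0$ with $n^2\equiv\pm e_i$ or $\pm2e_i$. There the two sides in (G2) differ by $t\La'(\xi^2_i)\,n^1\cdot\eta+o(t)$.

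For integer tuples $k^g=(k_i)_{i\in\cI_g}$ put
\[
Q_{gg'}:=\sum_{i\in\cI_g,\,l\in\cI_{g'}}\sigma_i\sigma_lT(|k_i|,|k_l|).
\]
If $t$ is small, $k^g/K$ is near $\xi^g$ and $K$ is large, then $|k^1_i|<K$ and
\begin{equation}\label{Q}
|Q_{22}|\asymp K^{\al+3},\qquad |Q_{11}|+|Q_{12}|\le|Q_{22}|/4 .
\end{equation}
We fix a small box $\mathcal B$ around $(\xi^1,\xi^2)$ and a small neighborhood of $\al_1$ on which all these open conditions hold. We also require that the resonant manifolds meet the interior of $\mathcal B$ for all $\al$ in this neighborhood.

\subsection{Divisors}
The moduli $|k_i|$ of the chosen frequencies are called \emph{populated}. All other nonzero frequencies are called \emph{normal}. For an integer vector $n$ with $|n|\le N$, and normal $j,j'$, the relevant divisors are
\begin{align*}
D_1&=\Om(j)-n\cdot\Om(k),&&j=n\cdot k,\\
D_2&=\Om(j)+\Om(j')-n\cdot\Om(k),&&j+j'=n\cdot k,\quad j,j'>0 .
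\end{align*}

\subsection{The low group}
Choose a point of $\mathcal M_6$ that satisfies (G1)--(G4) for $\al_1$. By the second part of (G4), the equation $\sum\La(\xi_i)=0$ defines an analytic function $\al=\al(\xi)$ on a small ball of $V_6$ around this point. Let $K'$ be large and let $k^0$ be an integer point with $k^0/K'$ in the ball. Then $\sum\Om(k_i^0)$ has a simple zero at an exponent
\[
\al_0=\al(k^0/K')+O(K'^{-2}).
\]

We claim that $k^0$ can be chosen so that, at $\al_0$, no divisor formed with the low group alone vanishes. For $D_1$ this follows from (G2). For $D_2$ with $n$ simple it follows from \eqref{super} and the strict convexity of $\Om$ at large arguments. For the other $n$, a zero of $D_2$ requires $K'f_n(k^0/K')+o(1)$ to be an integer, where $f_n$ is formed with $\al=\al(\xi)$. This function is not linear, by Lemma \ref{nonlinear} applied on the slice $\al(\xi)=\al_1$. By Weyl's theorem only a proportion $o(1)$ of the tuples is excluded.

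We fix such a $k^0$ once and for all. By (G3), (G4) and Lemma \ref{twist}, at $\al_0$ we have
\begin{equation}\label{low}
m:=Q_{00}\ne0,\qquad c_0:=\cA(k^0)\prod|k_i^0|^{1/2}\ne0,\qquad\sum_{i\in\cI_0}\sigma_iC_{|k_i|}\ne0 .
\end{equation}
The frequency of the pendulum will be $\lambda:=|2mc_0|^{1/2}\delta^3$. The shifted frequencies are
\[
\widetilde\Om(k):=\Om(k)+\delta^2\sum_{l\in\cI_0}T(k,|k_l|)\quad(k>0),\qquad\widetilde\Om(-k):=-\widetilde\Om(k).
\]

\subsection{The high groups}

\begin{proposition}\label{tuning}
For every large $K$ there are integer tuples $k^g\in V_{r_g}$, $g=1,2$, with $(k^1,k^2)/K\in\mathcal B$, and an open interval of exponents $\al=\al_0+O(\delta^2)$, on which the following hold.

(a) $|\sum_{\cI_0}\widetilde\Om(k_i)|<\delta^4$, and $\Delta_g:=\lambda^{-1}\sum_{\cI_g}\widetilde\Om(k_i)\in(\e^g/L,2\e^g/L)$ for $g=1,2$.

(b) The numbers $b_g:=Q_{0g}/m$ satisfy $|b_g|\lesssim K$ and $|\sin\pi b_g|>1/2$.

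(c) Let $n^H$ denote the high part of $n$, where $|n|\le N$. Then $n\cdot k=0$ only if $n\equiv0$. We have $|D_1|\gtrsim1$, and $|D_1|\gtrsim K^\al$ unless $n^H\equiv0$ or $\pm e_i$. If $|n^H|\le3r$ then $|D_2|>K^{-2}$.
\end{proposition}

Since $\al_0$ is a simple zero, there is $\al=\al_0+O(\delta^2)$ with $\sum_{\cI_0}\widetilde\Om(k_i)=0$. It suffices to prove the proposition for this $\al$, because it consists of finitely many open conditions.

We choose the high $k_i$ independently at random. The probability of $k_i=k$ is proportional to $\chi(k/K-\xi_i)$, where $\chi\ge0$ is a smooth bump adapted to $\mathcal B$. Put $\ell_K:=\lambda/L$. Let $\mathcal E_g$ be the event that $\sum_{\cI_g}k_i=0$ and that (a) and (b) hold for group $g$.

\begin{lemma}\label{llt}
We have $\mathbb P(\mathcal E_g)\gtrsim\ell_KK^{-1-\al}$. If $I\subset\cI_g$ and $|I|\ge r/40$ then, uniformly in $j$ and $t$,
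\[
\mathbb P\Big(\sum_Ik_i=j,\ \Big|\sum_I\widetilde\Om(k_i)-t\Big|\le2\ell_K\Big)\lesssim\ell_KK^{-1-\al}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{twist} and \eqref{low}, for $k\asymp K$ we have
\[
m^{-1}\sum_{l\in\cI_0}\sigma_lT(k,|k_l|)=A\widetilde\Om(k)+Bk+f(k),\qquad f(k)=C_*k^{2-\al}(1+o(1)),\quad C_*\ne0,
\]
with the corresponding estimates for derivatives. Extend $f$ as an odd function. When $\sum k_i=0$ and (a) holds, we have $b_g=\sum f(k_i)+o(1)$. For $|\vartheta|\le\pi$, $\tau\in\R$ and $l\in\{0,\pm1\}$ set
\[
\phi_i:=\mathbb E\exp i\big(\vartheta k_i+\tau\widetilde\Om(k_i)+2\pi lf(k_i)\big).
\]

Suppose that $|\tau|\le cK^{1-\al}$ with $c$ small. Then the derivative of the phase is less than $4$ in modulus. Poisson summation replaces the sum by an integral, up to $O(K^{-\infty})$. The derivatives of $\xi,\xi^\al,\xi^{2-\al}$ have a nonzero Wronskian, so van der Corput's lemma gives
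\begin{equation}\label{major}
|\phi_i|\lesssim\big(1+K|\vartheta|+K^\al|\tau|+|l|K^{2-\al}\big)^{-1/3}.
\end{equation}

Suppose that $cK^{1-\al}\le|\tau|\le K^{3\kappa+2}$. For $d\ge2$ the $d$th derivative of the phase has size $\varrho=|\tau|K^{\al-d}$. Choose $d=O(\kappa)$ so that $K^{-3/2}\le\varrho\le K^{-1/2}$. The $d$th derivative test \cite[Theorem 5.13]{Ti} gives
\[
|\phi_i|\lesssim\varrho^{1/(2^d-2)}+K^{-2^{2-d}}\varrho^{-1/(2^d-2)}\lesssim K^{-\sigma},
\]
where $\sigma>0$ depends only on $\kappa$. We take $r$ so large that $\sigma r/40\ge3\kappa+6$.

For the upper bound, majorize the window by a smooth bump and use Fourier inversion. The range $|\tau|>K^{3\kappa+2}$ is negligible, the middle range contributes $O(\ell_KK^{-4})$, and \eqref{major} gives $O(\ell_KK^{-1-\al})$.

For the lower bound, apply the same argument to
\[
\mathbb E\Big[\mathbf 1_{\sum k_i=0}\ \psi\Big(\ell_K^{-1}\sum\widetilde\Om(k_i)\Big)\Big(\frac14-\cos2\pi\sum f(k_i)\Big)\Big],
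\]
where $\psi\ge0$ is a bump supported in $(\e^g,2\e^g)$. The integrand is positive only on $\mathcal E_g$. By \eqref{major} the terms with $l=\pm1$ are $o(\ell_KK^{-1-\al})$. After division by $\ell_KK^{-1-\al}$, the term with $l=0$ converges. Its limit is a positive multiple of the density at the origin of $(\sum\xi_i,\gamma\sum\La(\xi_i))$, for the limiting distribution of $k/K$. This density is positive, because the map is a submersion and it vanishes at an interior point of the box.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tuning}]
We work on $\mathcal E_1\cap\mathcal E_2$. Replacing $n$ by an equivalent vector then changes a divisor by $O(\delta^2K^\al)$, which is negligible. The low part of $n$ contributes a bounded integer $p$ to $n\cdot k$, and $O(1)$ to $n\cdot\Om(k)$.

The first assertion in (c) follows from (G1). If $n^H\equiv0$, both divisors are $\gtrsim1$ by the choice of $k^0$. If $n^H\equiv\pm e_i$, then $j$ is normal only if $p\ne0$, and so $|D_1|\gtrsim K^{\al-1}$. In all other cases (G2) gives $|D_1|\gtrsim K^\al$.

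It remains to treat $D_2$ when $n^H\not\equiv0$ and $|n^H|\le3r$. In each high group, at least half of the entries of $n$ lie in $[-7,7]$. So $n$ is constant on a subset $I_g$ with at least $r/40$ elements. Subtracting these constants, we may assume that $n$ vanishes on $I_1\cup I_2$. If $n^H$ is simple, we use the representative in the definition.

We show that $|D_2|\le2K^{-2}$ can happen only on an event of probability $o(1)$ that does not involve the $k_i$ with $i\in I_1\cup I_2$. By Lemma \ref{llt}, the intersection of such an event with $\mathcal E_1\cap\mathcal E_2$ has probability $o(\mathbb P(\mathcal E_1\cap\mathcal E_2))$. There are boundedly many $n$, so this will complete the proof. In Cases 2--4 we write $k_i$ for $|k_i|$.

\emph{Case 1: $n^H$ is not simple.} If \eqref{root} has no root, then $|D_2|\gtrsim K^\al$. Otherwise a small divisor forces $\min(j,j')=Kf_n(k/K)+g(k/K)+o(1)$, where the continuous function $g$ accounts for the shift $p$. By Lemma \ref{nonlinear} and Weyl's theorem, this has probability $o(1)$.

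\emph{Case 2: $n^H=\sigma_ie_i$.} Write $j=k_i+u\ge j'=p-u$, with $u\ne0$. If $j'$ exceeds a large constant, \eqref{super} gives $|D_2|\gtrsim K^{\al-1}$. Otherwise $D_2=u\Om'(k_i)+O(1)$, and the same bound holds.

\emph{Case 3: $n^H=\sigma_ie_i+\sigma_le_l$ with $i\ne l$.} By convexity a small divisor forces, up to order, $j=k_i+u$ and $j'=k_l+u'$ with $u,u'$ bounded and nonzero. Then $D_2=u\Om'(k_i)+u'\Om'(k_l)+O(1)$. So $|k_i/k_l|^{\al-1}$ lies within $o(1)$ of a fixed finite set, which has probability $o(1)$.

\emph{Case 4: $n^H=2\sigma_ie_i$.} Write $j=k_i+u$ and $j'=k_i+u'$, with $u+u'=p$ and $u,u'\ne0$. By convexity a small divisor forces $p\le0$ and $|u|\lesssim K^{1/2}$. For fixed $u$ and $u'$,
\[
\pa_{k_i}D_2=\Om'(k_i+u)+\Om'(k_i+u')-2\Om'(k_i)\le-cK^{\al-3},
\]
since $\Om'$ is increasing and concave. As $\al-3>-2$, each $u$ excludes at most one $k_i$. The probability is therefore $O(K^{-1/2})$.
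\end{proof}

\section{Reduction to a finite-dimensional system}\label{nf}

From now on $\al$ lies in the interval of Proposition \ref{tuning}, and $s\in[s_0,M]$. All estimates are uniform in these parameters. We split $u=(z,w)$ into the populated modes $z_i=u_{k_i}$ and the normal modes $w$. The \emph{charge} $n$ of a monomial counts its factors $z_i$ minus its factors $\overline{z_i}$.

\subsection{The normal form}

\begin{lemma}\label{bnf}
There is an analytic symplectic map $\Phi$ on the complexified ball $\|u\|\le K^{-10}$ with the following properties. It preserves real functions, it changes only the modes $|k|\lesssim K$, and $\|\Phi(u)-u\|\lesssim K^9\|u\|^2$. The Taylor polynomial of degree $N$ of $F:=\cH\circ\Phi$ has real coefficients and no terms linear in $w$. Each of its terms quadratic in $w$ either has the form $w_j\overline{w_{j'}}$ with $j,j'>0$, times a monomial in $z,\overline z$, or has more than $3r$ high populated factors.
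\end{lemma}

\begin{proof}
We use the usual Birkhoff procedure, in two stages. In the first stage we remove the terms linear in $w$, degree by degree. The divisors are the $D_1$. In the second stage we remove the terms $w_jw_{j'}$ and $\overline{w_jw_{j'}}$, $j,j'>0$, that have at most $3r$ high populated factors. The divisors are the $D_2$. The generators of the second stage are quadratic in $w$, so they preserve what was achieved in the first, and they do not change $F(z,0)$. By conservation of momentum, all generators involve only frequencies $\lesssim K$.

On such frequencies the coefficients of degree $p$ of $\cH$, in the variables $u$, are $O(K^{\al-3+3p/2})$. In particular they are $O(K^{7(p-2)-2})$. This last bound propagates. Indeed, by Proposition \ref{tuning} (c) the generators have coefficients $O(K^{7(p-2)})$, and in a Poisson bracket the contracted frequency is determined by momentum. So the vector field of a generator of degree $p$ has norm $O(K^{3/2+7(p-2)}\|u\|^{p-1})$, and the bounds on $\Phi$ follow.
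\end{proof}

Let $F^0(z)$ be the Taylor polynomial of degree $N$ of $F(z,0)$. By Proposition \ref{tuning} (c), all its monomials have charge $n\equiv0$. Its terms of degree $2$ and $4$ are $\sum\Om(|k_i|)|z_i|^2$ and $\frac12\sum T(|k_i|,|k_l|)|z_i|^2|z_l|^2$. Its coefficients of degree $p$ are $O(K^{7p})$, and they are $O(1)$ if only low modes occur. Since $r$ is much larger than $\kappa$, we need sharper bounds for the resonant terms.

\begin{lemma}\label{trees}
The coefficient of $\prod_{\cI_0}z_i$ in $F^0$ is $c_0+O(\delta^2)$. For $g=1,2$, the coefficient of $\prod_{\cI_g}z_i$ has modulus $\asymp K^{\al-3+3r_g/2}$. The coefficient of its product with $e$ further factors is $O(K^{\al-3+3r_g/2+24e})$.
\end{lemma}

\begin{proof}
\emph{Step 1: trees.} A Poisson bracket joins a factor of one monomial to a factor of another. By induction over the first stage, every coefficient is a sum of $O(1)$ terms indexed by trees. The leaves are the factors of the monomial, and each edge carries the frequency dictated by momentum. A tree with $V$ vertices contributes a product of $V$ coefficients of $\cH$, divided by $V-1$ divisors $D_1$.

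These divisors belong to distinct subtrees, namely the generators, and any two of these subtrees are nested or disjoint. Each is bounded by exactly one normal edge and otherwise by populated edges. Let $t$ be the number of divisors that are not $\gtrsim K^\al$. Then a tree with $l$ leaves contributes $O(K^{\al-3+3l/2+\al t})$. So the upper bounds follow if we prove $t\le11e$.

\emph{Step 2: counting small divisors.} The bound is trivial if $e\ge r_g/10$, so assume that $e<r_g/10$. Call an edge \emph{soft} if its frequency is within $O(1)$ of $0$ or of some $\pm k_i$. By (G1), this means that the high charge of the leaves on one side is $\equiv0$ or $\pm e_i$.

The $e$ extra leaves have total charge zero on $\cI_g$. So a soft internal edge has a side that contains some number $e'\ge1$ of extra leaves, and at most $e'+1$ of the $r_g$ original leaves. These small sides are nested or disjoint, and together they contain at most $3e$ leaves. Hence there are at most $3e$ soft internal edges.

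Cut the tree along these edges. A subtree with a small divisor is bounded only by soft edges, so it is a union of some of the at most $3e+1$ pieces. It is not the whole tree. Therefore $t\le6e$.

\emph{Step 3: the leading coefficient.} Number the group $1,\dots,r_g$. The map $z\mapsto\Phi(z,0)$ conjugates the vector field of $F^0$ to that of $\cH$, up to degree $N-1$. In this identity compare the coefficients of $\prod_{i\in I}h_{k_i}$, for $I\subset\{1,\dots,r_g-1\}$. By (G1), such a monomial with $|I|\ge2$ occurs in the vector field of $F^0$ only if $|I|=r_g-1$.

For smaller $I$ we obtain exactly the recursion \eqref{rec}. For the full set we find that the coefficient of $\prod_{\cI_g}h_{k_i}$ in $F^0$ is $\cA(k^g)$, up to one error term. The error is $\sum_{\cI_g}\Om(k_i)$ times a Taylor coefficient of $\Phi$. For $g=0$ it is $O(\delta^2)$. For $g=1,2$, the coefficient of $\Phi$ is a sum over trees as above, with $e=0$ and one more divisor. So the error has relative size $O(\delta^2)$. The claim follows from (G3).
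\end{proof}

\subsection{The normal modes}
We will use initial data $u(0)=\Phi(z(0),0)$, with low amplitudes $O(\delta)$ and high amplitudes $O(a)$. These are trigonometric polynomials. We argue by contradiction, and assume:
\begin{equation}\label{contra}
\text{each datum used below has a global solution with }\sup_t\|h(t)\|_{H^s}\le M .
\end{equation}
Since $\|h\|_{L^2}\lesssim\delta$ is conserved, interpolation gives $\|u(t)\|\ll K^{-10}$ for all $t$. So $(z,w)=\Phi^{-1}u$ is defined for all time and follows the flow of $F$. By Lemma \ref{coef} (iv), it depends continuously on the datum.

\begin{lemma}\label{normal}
As long as $t\le a^{-r}$, the low $z_i$ are $O(\delta)$ and the high $z_i$ are $O(a)$, we have $\|w\|_{\ell^2}\le a^{4r}$. Moreover $z$ solves the Hamiltonian equations of $F^0$ up to an error $O(a^{7r})$.
\end{lemma}

\begin{proof}
We use a bootstrap. Suppose that $\|w\|_{\ell^2}\le a^{4r}$. Above the frequency $a^{-4r/s}\gg K$ we have $w=u$, which is controlled by \eqref{contra}. Splitting the sum at this frequency gives
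\[
\|w\|\lesssim a^{4r(1-2/s)}\le a^{3.9r}.
\]
Up to sign, $\frac d{dt}\sum_{j>0}|w_j|^2$ is the derivative of $F$ along the rotation $w_j\mapsto e^{i\vartheta}w_j$, $j>0$. Terms of the form $w_j\overline{w_{j'}}$ do not contribute, whatever their frequencies.

The function $F$ is bounded on the complex ball of radius $K^{-10}$. We choose $N$ so that $(K^{11}\delta)^{N-2}\le a^{10r}$. Cauchy's estimates and Lemma \ref{bnf} then give
\[
\Big|\frac d{dt}\|w\|_{\ell^2}^2\Big|\lesssim K^{30}\Big(a^{10r}\|w\|+(K^{12}a)^{3r}\|w\|^2+\|w\|^3\Big)\lesssim a^{10r}.
\]
Since $w(0)=0$, we get $\|w\|_{\ell^2}^2\lesssim a^{9r}$, which closes the bootstrap. In the same way $|\pa_z(F-F^0)|\lesssim K^{C}(a^{10r}+\|w\|^2)\lesssim a^{7r}$.
\end{proof}

\subsection{The reduced system}
Let $X:=\max_{\cI_2}k_i/K$ and $J_*:=M^2X^{-2s-1}a^2$. Write $u_{|k_i|}=\sqrt{I_i}e^{-i\vartheta_i}$ in the new coordinates, and put
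\[
\varphi_g=\sum_{\cI_g}\sigma_i\vartheta_i,\qquad I_i=I_i^0+\sigma_iJ_g\quad(i\in\cI_g).
\]
We choose $I_i^0=\delta^2$ on $\cI_0$. We choose $I_i^0=X^{-2s-1}J_*$ for the positive frequencies of group $2$, and $I_i^0=2J_*$ for all other high modes. The Hamiltonian $F^0$ depends on the angles only through the $\varphi_g$. So this relation between the actions is preserved by its flow, and the $(J_g,\varphi_g)$ are canonical variables. For the true solution we define $J_g$ by one mode of each group. By Lemma \ref{normal}, the relation then holds for the other modes up to $O(a^{6r})$.

Our goal is to move $J_2$ from about $0$ to about $J_*$, while keeping $|J_1|\le J_*$ and $|J_0|\lesssim\lambda$. Rescale by
\[
\tau=\lambda t,\qquad p=mJ_0/\lambda,\qquad q=\varphi_0,\qquad j_g=mJ_g/\lambda,\qquad j_*=mJ_*/\lambda .
\]
After shifting angles by $\pi$ if necessary, the rescaled Hamiltonian $mF^0/\lambda^2$ equals $Z+f_1+f_2+f_3$, up to a constant. Here, with $\td:=K^C\delta$ and $\widehat Q:=(Q_{gg'}/m)_{g,g'=1,2}$,
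\begin{equation}\label{model}
\begin{gathered}
Z=\tfrac12p^2+\cos q+\Delta\cdot j+(b\cdot j)\,p+\tfrac12j\cdot\widehat Qj+Z^\sharp(p,q,j),\qquad\|Z^\sharp\|_{C^4}\lesssim\td,\\
f_g=\mu_g(j_g)\big(\cos\varphi_g+O(\td)\big),\qquad\mu_g>0,\qquad g=1,2 .
\end{gathered}
\end{equation}

To see this, let $Z$ collect the monomials with no high charge; it is even in $q$. In $Z^\sharp$ we put the linear term in $p$, which is $O(\delta)$ by Proposition \ref{tuning} (a). We also put there the frequency shifts due to the high actions $I_i^0$, the variation of the coefficient of $\cos q$, and all other terms of degree at least $6$. Each of these is $O(\td)$ modulo a constant, since $\lambda\asymp\delta^3$ and $a^2\ll\delta^4$.

The term $f_g$ collects the monomials whose high charge is $\pm(1,\dots,1)$ on $\cI_g$ and zero on the other high group. Its form follows from Lemma \ref{trees}. Its error term can be differentiated in $p$ and the angles, and a derivative in $j$ costs a factor $1/|j_*|$. The remaining monomials form $f_3$, and they have at least $2r-4$ high factors.

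In the region considered we have $\mu_g(j_g)\asymp\mu_g(0)$. Put $\mu:=\mu_1(0)$ and $\nu:=\mu_2(0)$. By Lemma \ref{trees},
\begin{equation}\label{sizes}
\log(1/\mu)\in[0.99,1]\,rsL,\qquad\mu^{1.001}\le\nu\le\delta\mu,\qquad\mu^{0.001}\le|j_*|\le\delta^2,\qquad K^C\le\mu^{-0.001}.
\end{equation}
Also $f_3$ and its first derivatives are $O(\mu^{3/2})$, and $\mu\gtrsim a^r$. So, for $t\le a^{-r}$, the true solution satisfies the Hamiltonian equations of $Z+f_1+f_2$ up to $O(\mu^{3/2})$. It also conserves $Z+f_1+f_2$ up to $O(\mu^{3/2})$. These two facts and continuity in the data are all that we use in the construction.

\section{Diffusion}\label{diff}

\subsection{The equations near the separatrix}
The pendulum $Z$ has a saddle at $q=0$, $p=p_*(j)=O(\td)$. We define
\[
Z_*(j):=Z(p_*,0,j),\quad\omega:=\nabla Z_*,\quad P:=p-p_*,\quad E:=Z-Z_*,\quad\beta:=\pa_jZ-\omega .
\]
By \eqref{model} we have $\omega=\Delta+O(\td)$ and $\nabla\omega=\widehat Q+O(K^2)$. Moreover
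\[
E=\tfrac12P^2-(1-\cos q)+O(\td)(P^2+1-\cos q).
\]
Our solutions will stay in the region $P\gtrsim|\sin(q/2)|+\mu^{0.6}$. There, with primes denoting $d/d\tau$,
\begin{equation}\label{odes}
\begin{gathered}
q'=P(1+O(\td)),\qquad\beta_g=P(b_g+O(\td)),\qquad\varphi_g'=\omega_g+\beta_g+O(\mu^{0.9}),\\
j_g'=\mu_g(\sin\varphi_g+O(\td)),\qquad E'=\mu_1\beta_1\sin\varphi_1+O(\td\mu P).
\end{gathered}
\end{equation}
The last formula uses that $|\nabla E|\lesssim KP$ and $\nu\le\delta\mu$.

Let $j_1=\Gamma(j_2)$ be the level curve of $Z_*$ through $0$. On this curve put $R:=\omega_2/\omega_1$, so that $\Gamma'=-R$ and $R\in[\e/3,3\e]$. We start on the curve and keep $|E|\lesssim K^2\mu$. Conservation of energy then gives $j_1=\Gamma(j_2)+O(\mu^{0.99})$. With $\mathbf v:=(-\Delta_2/\Delta_1,1)$, \eqref{Q} gives
\begin{equation}\label{Rprime}
R'=(1+o(1))\,\mathbf v\cdot\widehat Q\mathbf v/\Delta_1,\qquad|\mathbf v\cdot\widehat Q\mathbf v|\asymp K^{\al+3}.
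\end{equation}
Finally we remove the oscillation of $j_2$ by setting $y:=j_2+\mu_2\cos\varphi_2/\omega_2$. Then
\begin{equation}\label{y}
y'=-(\mu_2/\omega_2)\,\beta_2\sin\varphi_2+O(\td\nu).
\end{equation}

\subsection{One turn of the pendulum}
Let $\tau_n$ be the time when $q=(2n+1)\pi$, and put $\theta_n:=\varphi_1(\tau_n)$. Let $E_n$ and $y_n$ be the values of $E$ and $y$ at the following \emph{checkpoint} $q=2\pi(n+1)-\mu^{1/3}$.

\begin{lemma}\label{turn}
Suppose that $\mu^{1.2}\le E_n\le\mu^{1.05}$. Then the solution reaches the next checkpoint in time $O(L)$, with $|E|\lesssim K\mu$ on the way, and
\begin{align}
\theta_{n+1}&=\theta_n+2\pi b_1+\Delta_1\log(1/E_n)+o(1),\label{t1}\\
E_{n+1}&=2\mu_1\sin(\pi b_1)\big(\sin\theta_{n+1}+O(\e)\big),\label{t2}\\
y_{n+1}&=y_n+\zeta(y_n)\big(\sin\varphi_2(\tau_{n+1})+O(\e)\big),\label{t3}\\
\varphi_2(\tau_{n+1})&=\varphi_2(\tau_n)+R(y_n)\big(\theta_{n+1}-\theta_n-\eta_1(y_n)\big)+\eta_2(y_n)+O(\mu^{0.8}).\label{t4}
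\end{align}
Here $\zeta:=-2\mu_2\sin(\pi b_2)/\omega_2$, evaluated on the curve $\Gamma$. The functions $\eta_g$ do not depend on the solution, and $\eta_g-2\pi b_g=O(\td)$ in $C^1$.
\end{lemma}

\begin{proof}
By \eqref{odes}, $|dE/dq|\lesssim K\mu$. Put $\bar q:=q-2\pi(n+1)$. For $|\bar q|\le\pi$ we get
\[
|E-E_n|\lesssim K\mu(|\bar q|+\mu^{1/3})=o(E_n+\bar q^2).
\]
So the solution stays in the region above and passes the saddle, and
\[
\tau_{n+1}-\tau_n=(1+O(\td))\int_{-\pi}^\pi\frac{d\bar q}{\sqrt{2E+4\sin^2(\bar q/2)}}=\log(1/E_n)+O(1).
\]
It then reaches the next checkpoint, because $K\mu\ll\mu^{2/3}$. Integrating the equation for $\varphi_1$ gives \eqref{t1}.

By \eqref{odes} and \eqref{y}, both \eqref{t2} and \eqref{t3} follow from
\begin{equation}\label{kick}
\int\beta_g\sin\varphi_g\,d\tau=2\sin(\pi b_g)\sin\varphi_g(\tau_{n+1})+O(\e),
\end{equation}
where the integral is taken between the two checkpoints. The pendulum approaches the saddle exponentially. So the times $|\tau-\tau_{n+1}|\ge3L$ contribute $o(1)$, and
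\[
\varphi_g(\tau_{n+1}\pm3L)=\varphi_g(\tau_{n+1})\pm\pi b_g+O(\e).
\]
On the remaining interval we write $\beta_g=\varphi_g'-\omega_g+O(\mu^{0.9})$ and integrate. Since $\omega_gL=O(\e)$, this gives \eqref{kick}.

Between $\tau_n$ and $\tau_{n+1}$ we have $j=(\Gamma(y_n),y_n)+O(\mu^{0.99})$. Therefore
\[
\varphi_2'-R(y_n)\varphi_1'=\beta_2-R(y_n)\beta_1+O(\mu^{0.9}).
\]
Both $\beta_g$ and $\pa_pE$ vanish at the saddle and are even in $q$. So $G_g:=\beta_g/\pa_pE$ equals $b_g+O(\td)$, and it is Lipschitz in $(P,j)$ with constant $O(\td)$ on the cone $P\gtrsim|\sin(q/2)|$.

Let $P_0(q,j)$ be the upper separatrix, and define $\eta_g(y):=\int_0^{2\pi}G_g(P_0,q,j)\,dq$ at $j=(\Gamma(y),y)$. Since $|P-P_0|\lesssim|E|/P$, we have $\int|P-P_0|\,dq\lesssim\int|E|\,d\tau\lesssim K^2\mu L$. Hence $\int_{\tau_n}^{\tau_{n+1}}\beta_g\,d\tau=\eta_g(y_n)+O(\mu^{0.8})$, which proves \eqref{t4}.
\end{proof}

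\subsection{The itinerary}
Choose $\theta_0^*\in\{0,\pi\}$ with $\sin(\pi b_1)\cos\theta_0^*<0$. We will choose target phases $\theta_n^*\in\theta_0^*+2\pi\Z$ such that
\begin{equation}\label{wait}
\theta_{n+1}^*-\theta_n^*-2\pi b_1\in\Delta_1\log(1/\mu)\,[1.1,\,1.1+\e].
\end{equation}
Since $r$ is large, \eqref{sizes} gives $\Delta_1\log(1/\mu)\ge100\e^{-2}$. So there are at least $10/\e$ consecutive choices at each step. Define
\[
\Theta_n(y):=R(y)\big(\theta_{n+1}^*-\theta_n^*-\eta_1(y)\big)+\eta_2(y),\qquad\mathfrak t:=1.1\log(1/\mu)\,\mathbf v\cdot\widehat Q\mathbf v .
\]
By \eqref{Rprime} and \eqref{wait}, $\Theta_n'=\mathfrak t(1+O(\e))$.

The function $\zeta$ has constant sign. Choose $\psi^\circ\in\pi/4+(\pi/2)\Z$ such that
\[
j_*\zeta\sin\psi^\circ>0,\qquad\mathfrak t\zeta\cos\psi^\circ>0 .
\]
The first condition makes the kicks point towards $j_*$. The second makes the motion of group $2$ hyperbolic, which we use for shadowing. We define a reference sequence by $y_0^*=0$, $\psi_0^*=\psi^\circ$ and
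\[
\psi_{n+1}^*=\psi_n^*+\Theta_n(y_n^*),\qquad y_{n+1}^*=y_n^*+\zeta(y_n^*)\sin\psi_{n+1}^* .
\]
Consecutive choices of $\theta_{n+1}^*$ change $\Theta_n$ by $2\pi R\in[2\e,20\e]$. So we can choose $\theta^*_{n+1}$ such that $\psi_{n+1}^*=\psi^\circ+O(\e)$ modulo $2\pi$.

Then $y_n^*$ moves monotonically towards $j_*$, in steps of size $\asymp\nu L$. Let $n_*$ be the first index at which it has passed $j_*$. The $n_*$ turns take a time $t\lesssim|j_*|/(\nu\lambda)\lesssim a^{2-r}$. This is within the range of Lemma \ref{normal}.

\subsection{Shadowing}
For a true solution put
\begin{gather*}
\psi_n:=\varphi_2(\tau_n)-R(y_n)(\theta_n-\theta_n^*),\qquad\varrho_n:=\big(\mathfrak t\,\zeta(y_n^*)\cos\psi^\circ\big)^{1/2},\\
e_n:=\psi_n-\psi_n^*,\qquad d_n:=\mathfrak t(y_n-y_n^*)/\varrho_n,\qquad U_n^\pm:=e_n\pm d_n,\\
X_n:=\theta_n+2\pi b_1+\Delta_1\log\frac1{\max(E_n,\mu^2)}-\theta_{n+1}^* .
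\end{gather*}
By \eqref{sizes}, $\mu^{0.51}\le\varrho_n\le\mu^{0.49}$. If $|\theta_n-\theta_n^*|\le2$, then \eqref{wait} shows that
\begin{equation}\label{X}
E_n\le0\Rightarrow X_n>1,\qquad E_n\gtrsim\mu\Rightarrow X_n<-1,\qquad|X_n|\le1\Rightarrow\mu^{1.2}\le E_n\le\mu^{1.05}.
\end{equation}

Suppose that $|\theta_n-\theta_n^*|\le2$, $|X_n|\le1$ and $|U_n^\pm|\le\sqrt\e$. Then Lemma \ref{turn} applies, and $\theta_{n+1}-\theta_{n+1}^*=X_n+o(1)$. By \eqref{t2}, \eqref{X} and the choice of $\theta_0^*$,
\begin{equation}\label{exit1}
X_n=\pm1\quad\Longrightarrow\quad\pm X_{n+1}>1 .
\end{equation}
By \eqref{t4}, $\psi_{n+1}=\psi_n+\Theta_n(y_n)+O(\mu^{0.8})$. In \eqref{t3} we may replace $\varphi_2(\tau_{n+1})$ by $\psi_{n+1}$, because $R=O(\e)$. We subtract the reference sequence. The relative change of $\varrho_n$ in one step is $O(\nu L/|j_*|)=o(\varrho_n)$, so
\[
e_{n+1}=e_n+\varrho_n(d_n+O(\e)),\qquad d_{n+1}=d_n+\varrho_n(e_n+O(\e)).
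\]
That is, $U_{n+1}^\pm=U_n^\pm\pm\varrho_n(U_n^\pm+O(\e))$. Since $\e$ is small, $|U_{n+1}^-|\le\sqrt\e$, and
\begin{equation}\label{exit2}
U_n^+=\pm\sqrt\e\quad\Longrightarrow\quad\pm U_{n+1}^+>\sqrt\e .
\end{equation}

We now define a two-parameter family of data. For $\mathbf x=(x_1,x_2)\in[-1,1]^2$ take $w=0$ and
\begin{gather*}
q=\pi,\qquad\varphi_1=\theta_0^*,\qquad\varphi_2=\psi^\circ+\sqrt\e\,x_2,\\
j_2=\sqrt\e\,x_2\varrho_0/\mathfrak t,\qquad j_1=\Gamma(j_2),\qquad E=-K^2\mu x_1,\qquad P>0 .
\end{gather*}
The remaining angles are fixed arbitrarily. All these solutions reach the first checkpoint, with
\[
E_0=-K^2\mu(x_1+o(1)),\qquad U_0^+=2\sqrt\e\,x_2+o(1),\qquad U_0^-=o(1).
\]

Let $\mathcal S:=(-1,1)^2$, $g_{-1}(\mathbf x):=\mathbf x$ and $g_n:=(X_n,U_n^+/\sqrt\e)$. Define open sets
\[
O_0:=\mathcal S,\qquad O_{n+1}:=\{\mathbf x\in O_n:g_n(\mathbf x)\in\mathcal S\}.
\]
By induction $g_n$ is defined on $\overline{O_n}$. It is continuous there, because $q'>0$ at the times involved. By \eqref{X}, \eqref{exit1} and \eqref{exit2}, if a component of $g_{n-1}$ equals $\pm1$, then the same component of $g_n$ has the same sign and modulus greater than $1$.

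It follows inductively that $g_{n-1}(\pa O_n)\subset\pa\mathcal S$. It also follows that the linear homotopy from $g_{n-1}$ to $g_n$ has no zero on $\pa O_n$. By homotopy invariance and excision,
\[
\deg(g_n,O_n,0)=\deg(g_{n-1},O_n,0)=\deg(g_{n-1},O_{n-1},0)=\dots=1 .
\]
So $O_{n_*+1}$ is not empty. The corresponding solution has $|y_n-y_n^*|\lesssim\mu^{0.49}$ for all $n\le n_*$. Hence it stays in the region of section \ref{nf}, and at some time $T\le a^{-r}$ it has $J_2=(1+o(1))J_*$.

\subsection{Proof of Proposition \ref{mainprop}}
It remains to compute the Sobolev norms. In the Taylor polynomial of $\Phi(z,0)-z$, the monomials with no high factor are $O(\delta^2)$ and have bounded frequency. The others are $O(\td a)$ and have frequency $\lesssim K$. The Taylor remainder is $O(a^{2})$. So $\Phi(z,0)-z$ contributes $o(1)$ to the $H^s$ norm of $h$. The low modes also contribute $o(1)$.

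Recall that $a^2K^{2s+1}=1$. By \eqref{ratio}, every datum in the family satisfies
\[
\|h(0)\|_{H^s}^2=2\sum_i|k_i|^{2s+1}I_i^0+o(1)\le16M^2r\,(2/X)^{2s+1}+o(1)<M^{-2}.
\]
At time $T$ the mode of frequency $XK$ has action at least $(1+o(1))J_*$. By Lemma \ref{normal}, the normal modes change it by a negligible amount in the original coordinates. Therefore
\[
\|h(T)\|_{H^s}^2\ge(2+o(1))(XK)^{2s+1}J_*=(2+o(1))M^2 .
\]
For large $K$ this contradicts \eqref{contra}. So some datum in the family has no global solution bounded by $M$. The interval of exponents in Proposition \ref{tuning} lies in any prescribed neighborhood of $\al_1$, and the proof is complete. \qed

\end{document}
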